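\documentclass[12pt]{amsart}
\usepackage{amssymb,amscd}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\LAlb}{LAlb}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}
\newcommand{\DM}{\mathrm{DM}_{\mathrm{gm}}}
\newcommand{\NM}{\mathrm{NM}}
\newcommand{\Q}{\mathbb{Q}}
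\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\by}[1]{\xrightarrow{#1}}

\begin{document}

\title{On Beilinson's formula for Chow groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a subfield of $\C$, we apply Nori's construction to the smooth projective varieties which satisfy the Lefschetz standard conjecture, a class containing all abelian varieties, surfaces and complete intersections. We prove unconditionally that Beilinson's formula holds in the resulting abelian category of mixed motives: the graded pieces of S.~Saito's filtration on Chow groups are the predicted Ext groups, in all degrees and codimensions. Granting the standard conjectures, it follows that a Bloch--Beilinson filtration exists if and only if Nori's motives compute Chow groups, and that $1$-motives are then closed under extensions, as predicted by Deligne.\\

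\noindent{\sc R\'esum\'e.} Sur un sous-corps de $\C$, nous appliquons la construction de Nori aux vari\'et\'es projectives lisses qui v\'erifient la conjecture standard de type Lefschetz, et d\'emontrons la formule de Beilinson dans la cat\'egorie ab\'elienne obtenue. Sous les conjectures standard, il en r\'esulte qu'une filtration de Bloch--Beilinson existe si et seulement si les motifs de Nori calculent les groupes de Chow, et que les $1$-motifs sont alors stables par extensions.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Beilinson \cite{Be} predicted that the rational Chow groups of a smooth projective variety $X$ carry a finite filtration such that
\begin{equation}\label{formula}
\gr_F^\nu\CH^r(X)\simeq \Ext^\nu_{\cM}\bigl(\un,H^{2r-\nu}(X)(r)\bigr),
\end{equation}
where $\cM$ is an abelian category of mixed motives. In level $\le 1$ the picture is complete. Following Voevodsky and Orgogozo, Barbieri-Viale and Kahn \cite{BVK} identify the Ext groups of Deligne's $1$-motives with groups of morphisms in Voevodsky's category, and their functor $\LAlb$ extracts the $1$-motivic part of any effective motive. But $1$-motives up to isogeny have no $\Ext^2$, so they do not see the Albanese kernel, and $\LAlb$ has no analogue in higher level.

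\bigskip
Each side of \eqref{formula} has had a candidate for a long time. On the left is the filtration of S.~Saito \cite{SS}, defined by means of correspondences. On the right is Nori's universal abelian category. Both constructions make sense for the class $\cV$ of smooth projective varieties satisfying the Lefschetz standard conjecture. This class contains curves, surfaces, abelian varieties and projective spaces, and is stable under products and hyperplane sections.

\emph{We prove that \eqref{formula} holds for these two candidates, for all $X\in\cV$ and all $r$ and $\nu$} (Theorem \ref{main}). No conjecture is assumed. For instance, if $X$ is any surface, $\Ext^2_\cM(\un,H_2(X))$ is the Albanese kernel of $X$ modulo $F^3$ (Corollary \ref{surfaces}). What remains of Beilinson's prediction on $\cV$ is the single statement $F^{r+1}\CH^r(X)=0$, which does not involve mixed motives.

\bigskip
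The closest earlier result is due to M.~Saito (see \cite{MS}). \emph{Assuming the Hodge conjecture for all varieties}, he obtained \eqref{formula} in the category of mixed Hodge structures of geometric origin, for the filtration induced by his cycle map. Tubach \cite{Tu} proved that Nori's motives compute all of motivic cohomology \emph{if motivic $t$-structures exist}. Without hypothesis, Ayoub and Barbieri-Viale \cite{ABV} used $\LAlb$ to compute extensions of $1$-motives among effective Nori motives.

\bigskip
Jannsen \cite{J2} arranged Beilinson's conjecture in versions of increasing strength. The weakest only asks for a filtration, and he showed that it is equivalent to Murre's conjectures. Under the standard conjectures, Theorem \ref{equivalence} shows that this weakest version implies the version in which Chow groups are groups of morphisms in $D^b(\cM)$, and that one may take Nori's category for $\cM$. It also implies the form inside $\cM$ of Deligne's conjecture \cite[2.4]{D2}, that an extension of $1$-motives is a $1$-motive (Theorem \ref{deligne}). Unlike in \cite{ABV}, the extension is not required to be effective.

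\subsection*{General assumptions and notations}
\emph{We fix a subfield $k$ of $\C$. Chow groups, homology and motives have rational coefficients. We write $\DM$ for Voevodsky's category \cite{V}, $M(X)$ for the covariant motive of $X$, and $M\{n\}$ for $M(n)[2n]$. The Betti homology of $M\in\DM$ is $H_*(M)$. A morphism $f$ is a {\rm ghost} if $H_*(f)=0$. We put $\fib(f)=\cone(f)[-1]$.}

\section*{Outline}

\subsection{A graded category of correspondences}
Let $\cI$ be the ideal of homologically trivial Chow correspondences. The quotient $\cI^n/\cI^{n+1}$ splits into K\"unneth components. We call $A^n$ the part which raises the homological degree by $n$. It computes the left hand side of \eqref{formula} (Proposition \ref{saito}).

\subsection{Quadraticity}
The central result is that the graded category $A$ is \emph{quadratic} (Theorem \ref{quadratic}). Its proof needs a substitute for Nori's cellular filtrations. Those involve arbitrary subvarieties, for which the Lefschetz conjecture is unknown. We show instead that rational equivalence of $w$-cycles is generated by members of $\cV$ of dimension $\le w+1$ (Theorem \ref{theta}), and then work with general hyperplane sections only (Theorem \ref{efface}).

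\subsection{From cycles to extensions and back}
A homologically trivial correspondence defines an extension in $\cM$. Quadraticity turns this into a map $A^n\to\Ext^n$, which is onto for reasons of weights. To see that it is injective we construct an exact functor from $\cM$ to linear complexes over $A$ (Proposition \ref{L}). Feeding a cycle-theoretic functor into Nori's universal property is the method of \cite{ABV}; here linear complexes take the place of $\LAlb$.

\subsection{Caveat}
We do not prove that Saito's filtration is separated, and we do not compute higher Chow groups. Our category $\cM$ is Nori's category of all mixed motives if the Lefschetz conjecture holds for all varieties. Otherwise we do not know that it is a full subcategory of it.

\subsection*{A small reading guide}
One may start with the definitions in \S\ref{ssV}, \S\ref{ssF} and \S\ref{ssM} and go on to Section \ref{sformula}. Sections \ref{srat} and \ref{sskel} are used only through Corollary \ref{chain}.

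\numberwithin{equation}{subsection}

\part{Cycles and correspondences}

\section{Motives of the class $\cV$}

\subsection{Pure motives}\label{ssV}

\begin{defn}
We denote by $\cV$ the class of smooth projective $k$-schemes whose connected components satisfy the Lefschetz standard conjecture: the inverses of the hard Lefschetz isomorphisms are induced by algebraic correspondences.
\end{defn}

We use the following facts from \cite[\S\S2--3]{Kl}. The class $\cV$ contains projective spaces, abelian varieties and all smooth projective varieties of dimension $\le2$. It is stable under products and smooth hyperplane sections. On its members, the K\"unneth and primitive projectors are algebraic, and homological and numerical equivalence agree.

Let $\cC\subset\DM$ be the full subcategory of direct summands of finite sums of objects $M(X)\{n\}$, with $X\in\cV$ and $n\in\Z$. It is a rigid tensor category of Chow motives. Multiplying by projective spaces, one sees that each of its objects is a summand of some $M(X)\{-w\}$ with $X\in\cV$ equidimensional and $w\ge0$. We put $\CH(M)=\Hom(\un,M)$, so that
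\[\CH(M(X)\{-w\})=\CH_w(X),\qquad \CH(M(X)^\vee\{r\})=\CH^r(X).\]
Note that $H_\nu(M(X)^\vee\{r\})=H^{2r-\nu}(X)(r)$.

Let $\cI$ be the ideal of ghosts of $\cC$. Its powers $\cI^m$ under composition are tensor ideals. We write $\cC_m$ for the pseudo-abelian hull of $\cC/\cI^m$, and $\cS=\cC_1$. By Jannsen's theorem \cite{J1}, $\cS$ is abelian and semi-simple. We have $\cS=\bigoplus_i\cS_i$, where $\cS_i$ consists of the objects with homology concentrated in degree $i$. The image in $\cS$ of an object $M$ of $\cC$ or $\cC_m$ is written $h(M)=\bigoplus h_i(M)$.

\begin{lemma}
The class $\cV$ is stable under projective bundles, and under blow-ups with centre in $\cV$.
\end{lemma}

\begin{proof}
The motive of the new variety lies in $\cC$. Its hard Lefschetz morphisms are isomorphisms on homology, hence are invertible in the semi-simple category $\cS$.
\end{proof}

\subsection{Weights}\label{ssW}
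Let $\cD$ be the thick subcategory of $\DM$ generated by $\cC$. By Bondarko \cite{Bo1,Bo2}, it has a bounded weight structure with heart $\cC$, and there is a triangulated functor
\[t:\cD\to K^b(\cC)\]
which is the identity on $\cC$. Any $M\in\cD$ is a successive extension of objects $M^i[-i]$, where $M^\bullet$ represents $t(M)$. More precisely there are exact triangles $w_{\le m}M\to M\to w_{>m}M\by{+1}$, in which $w_{\le m}M$ is built from the $M^i[-i]$ with $-i\le m$ and $w_{>m}M$ from the others.

Huber's realisation \cite{Hu} makes $H_*$ a homological functor to mixed Hodge structures. As $H_j(M^i)$ is pure of weight $-j$, the spectral sequence of the above filtration degenerates at $E_2$. Hence $W_mH_0(M)$ is the image of $H_0(w_{\le m}M)$, and we have natural isomorphisms
\begin{equation}\label{grW}
\gr^W_{-j}H_n(M)\simeq H^{j-n}\bigl(H_j(M^\bullet)\bigr).
\end{equation}

\section{Rational equivalence inside $\cV$}\label{srat}

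\subsection{Statement of the theorem}
Fix $X\in\cV$ and $w\ge0$. Consider the $\Q$-vector space with basis the isomorphism classes $[W]$ of connected $X$-schemes $W\in\cV$ of dimension $w$. A disjoint union stands for the sum of its components. Call $\sum n_j[W_j]$ an \emph{elementary relation} if there are an $X$-scheme $W'\in\cV$ of dimension $\le w+1$ and $X$-morphisms $W_j\to W'$ such that $\sum n_j[W_j]$ pushes forward to $0$ in $\CH_w(W')$. Let $\Theta$ be the quotient by the span of the elementary relations.

\begin{thm}\label{theta}
The push-forward $\Theta\to\CH_w(X)$ is bijective.
\end{thm}

Surjectivity is the familiar expression of cycles through complete intersections in flag bundles; see \cite{KV} for a much finer integral statement. For injectivity we construct an inverse, in the manner of the Riemann--Roch theorems of \cite{LM}.

\subsection{Proof of Theorem \ref{theta}}
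Let $P\in\cV$ be a connected $X$-scheme of dimension $w+m$; all constructions are extended additively to disconnected $P$. Put $S(P)=\Sym(\Pic(P)\otimes\Q)$.

\emph{Step 1. Products of divisors.} Let $H_1,\dots,H_m$ be very ample divisors on $P$ whose partial intersections are all smooth of the expected dimension. These intersections belong to $\cV$. The class $[H_1\cap\dots\cap H_m]\in\Theta$ is unchanged when one $H_j$ moves in its linear system, and is additive in $\cO(H_j)$: both facts are elementary relations with $W'=\bigcap_{l\ne j}H_l$. Two such tuples in the same linear systems can be linked to a general one by changing one divisor at a time. We therefore get a linear map
\[\textstyle\int_P:S(P)\to\Theta,\]
which we take to be zero outside degree $m$. If $D\in\cV$ is a smooth divisor of $P$, possibly empty, cutting by general very ample divisors gives
\begin{equation}\label{div}
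\textstyle\int_P[D]\,x=\int_Dx|_D\qquad(x\in S(P)).
\end{equation}

\emph{Step 2. Towers.} Let $\pi:F\to P$ be a tower of projective bundles, of relative dimension $e$. Let $\theta\in S^a(F)$ with $a\le e$, and let $\deg\theta$ be its degree on the fibres, which is $0$ if $a<e$. Then
\begin{equation}\label{tower}
\textstyle\int_F\theta\,\pi^*x=\deg\theta\cdot\int_Px .
\end{equation}
Indeed, we may assume that $x$ is a product of $m+e-a$ very ample classes. By \eqref{div} we may cut $P$ down to a variety $P'$ of dimension $w+a-e\le w$, and take $x=1$. Then \eqref{tower} is an elementary relation with $W'=P'$.

\emph{Step 3. Chern roots.} Let $E$ be a vector bundle of rank $b$ on $P$, with a filtration by subbundles whose quotients are line bundles $\lambda_1,\dots,\lambda_b$. Let $\xi=\cO(1)$ on $\pi:\P(E)\to P$. The filtration gives a chain of projective subbundles, each a divisor of class $\xi-\lambda_j$ in the previous one, the last being empty. By \eqref{div}, $\int_{\P(E)}$ kills all multiples of $\prod(\xi-\lambda_j)$. Dividing by this polynomial and using \eqref{tower}, we find
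\[\textstyle\int_{\P(E)}\xi^{b-1+a}\pi^*x=\int_P\sigma_a(\lambda)\,x ,\]
where $\sigma_a$ is the complete symmetric polynomial of degree $a$. Hence, for any symmetric polynomial $f$, the class $\int_Pf(\lambda)x$ does not depend on the filtration of $E$.

\emph{Step 4. Arbitrary cycles.} Let $f$ be a formal polynomial of degree $m$ in the Chern characters $\ch_a(E_l)$ of some vector bundles on $P$. Choose a tower $F\to P$ on which the $E_l$ acquire filtrations as above, and $\theta\in S^e(F)$ with $\deg\theta=1$. Put $\tau(f)=\int_F\theta f(\lambda)$. Steps 2 and 3, applied to the fibre product of two towers, show that $\tau(f)$ is independent of the choices.

The map $E\mapsto\tau(\ch_mE)$ is additive on exact sequences, so it defines $\tau_m:K_0(P)\otimes\Q\to\Theta$. The Adams operation $\psi^jE$ is an integral combination of tensor products of exterior powers of $E$, and its Chern roots are formally the $j\lambda_i$. Therefore
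\[\tau_m\Bigl(\prod_l\psi^{j_l}E_l\Bigr)=\sum_{\sum a_l=m}\ \prod_lj_l^{a_l}\cdot\tau\Bigl(\prod_l\ch_{a_l}E_l\Bigr).\]
In particular $\tau_m\psi^j=j^m\tau_m$. Since $\ch:K_0(P)\otimes\Q\to\CH^*(P)$ is bijective, $\tau_m=s_P\circ\ch_m$ for a unique linear map
\[s_P:\CH_w(P)\to\Theta .\]
Comparing the coefficients of the monomials in the $j_l$, we get $s_P(f)=\tau(f)$ for all $f$. From this, \eqref{div} and \eqref{tower} we obtain:
\begin{enumerate}
\item[(i)] $s_P([D]\cdot z)=s_D(z|_D)$ for a smooth divisor $D\in\cV$;
\item[(ii)] $s_{\P(E)}=s_P\circ\pi_*$ (check this on the classes $\xi^a\pi^*z$ with $a<b$);
\item[(iii)] $s_P([P])=[P]$ if $\dim P=w$.
\end{enumerate}
By construction, $s_X$ is a section of $\Theta\to\CH_w(X)$.

\emph{Step 5. Conclusion.} Let $g:W\to X$ be a generator of $\Theta$. We must show that $s_X(g_*[W])=[W]$. Embed $W$ in $P=X\times\P^N$ over $X$, with $N\ge1$. By (ii), $s_X(g_*[W])=s_P([W])$. Let $\hat P$ be the blow-up of $P\times\P^1$ along $W\times0$, and $z$ the class of the strict transform of $W\times\P^1$. The fibre $P$ of $\hat P$ at $\infty$ is linearly equivalent to the fibre $D+\tilde P$ at $0$, where $D$ is the exceptional divisor. Now $z$ restricts to $[W]$ on $P$, to $0$ on $\tilde P$, and to a section of the projective bundle $D\to W$. By (i), (ii) and (iii),
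\[s_P([W])=s_D(z|_D)=s_W([W])=[W].\]
This proves Theorem \ref{theta}.\qed

\section{Skeleta}\label{sskel}

\subsection{Definition and first examples}

\begin{defn}
Let $\cD_{\le n}$ be the class of $N\in\cD$ such that $H_j(N)=0$ for $j>n$. An \emph{$n$-skeleton} of $M\in\cD$ is a morphism $N\to M$, with $N\in\cD_{\le n}$, which is surjective on $H_n$.
\end{defn}

If $N$ were allowed to be any object of $\DM$, skeleta would be supplied by Nori's basic lemma, or by Ayoub's connectivity theorem \cite{Ay}. We have to stay inside $\cD$.

\begin{lemma}\label{modify}
Let $M\to M'\to Q\by{+1}$ be an exact triangle with $Q\in\cD_{\le n+1}$. If $M'$ has an $n$-skeleton, so has $M$.
\end{lemma}

\begin{proof}
If $N'\to M'$ is an $n$-skeleton, then $\fib(N'\to Q)$ lies in $\cD_{\le n}$ and maps to $M$. This map is onto on $H_n$ by the four lemma.
\end{proof}

\begin{lemma}\label{open}
Let $U=P-Z$, where $P\in\cV$ and $Z$ is a simple normal crossing divisor whose closed strata belong to $\cV$. Then $M^c(U)$ lies in $\cD$ and has an $n$-skeleton for every $n$.
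\end{lemma}

\begin{proof}
The localisation triangles show that $M^c(U)\in\cD$. We may assume $P$ connected, of dimension $d$. As $M^c(U)=M(U)^\vee\{d\}$, it suffices to treat $M(U)^\vee$.

We first use Jouanolou's device. Embed $P$ in $\P^N$, replace $P$ by $P\times\check\P^N$, and replace $Z$ by the union of $Z\times\check\P^N$ and the incidence divisor. The new strata are projective bundles over the old ones, $M(U)$ is unchanged, and $U$ is now affine.

Put $m=-n-1$, and let $L$ be a general linear section of $P$ of dimension $m$ (empty if $m<0$, equal to $P$ if $m\ge d$). The strata of $(L,Z\cap L)$ are in $\cV$, so $M(U,U\cap L)\in\cD$. By the Lefschetz theorem for quasi-projective varieties \cite[II.1.2]{GM}, $H^j(U,U\cap L)=0$ for $j\le m$. As $U\cap L$ is affine, $H^{m+1}(U\cap L)=0$. Thus $M(U,U\cap L)^\vee\to M(U)^\vee$ is an $n$-skeleton.
\end{proof}

\subsection{Commutative squares}

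\begin{prop}\label{square}
Let
\[\begin{CD}W@>>>Y_1\\@VVV@VVV\\Y_0@>>>X\end{CD}\]
be a commutative square of morphisms between members of $\cV$. Let $K\in\cD$ be the motive of the complex $[W]\to[Y_0]\oplus[Y_1]\to[X]$, with $X$ in degree $0$. Then $K$ has an $n$-skeleton for every $n$.
\end{prop}

\begin{proof}
\emph{Step 1. Reduction to closed immersions.} Choose $N\ge\max(n,1)$. For each vertex $V\in\{W,Y_0,Y_1\}$, choose an embedding of $V$ in a projective space $\P_V$ of positive dimension. Let $s_V:\P_V\times\P^N\to\Pi_V$ be the Segre embedding, and $\Pi$ the product of the three $\Pi_V$. For each of the four vertices $V'$, let $\tilde V'\subset V'\times\Pi$ consist of the points $(x,(p_V))$ such that
\[p_V\in s_V(\{x_V\}\times\P^N)\]
whenever $V=V'$ or the square contains an arrow $V'\to V$. Here $x_V$ is the image of $x$ in $V$.

Each $\tilde V'$ is a product of $V'$ with projective spaces, and $\tilde X=X\times\Pi$. The $\tilde V'$ form a commutative square. The maps $\tilde V\to\tilde X$ are closed immersions of positive codimension, since the coordinate $p_V$ determines $x$. The inclusions $\tilde V'\subset V'\times\Pi$ are bijective on $H_j$ for $j\le2N$, by the Leray--Hirsch theorem. Hence $\tilde K\to K\otimes M(\Pi)\to K$ is onto on $H_n$, and we may replace the square by the new one.

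\emph{Step 2.} In $X\times\P^1$, consider
\[Z=(Y_0\times0)\cup(W\times\P^1)\cup(Y_1\times1),\]
and let $U$ be its complement. By the localisation and closed Mayer--Vietoris triangles \cite[\S4.1]{V}, $M^c(U)$ is the motive of
\[[W]\oplus[W]\to[Y_0]\oplus[W\times\P^1]\oplus[Y_1]\to[X\times\P^1].\]
If we replace $\P^1$ by $\mathbb A^1$ or by a point, we get $K$. So $K$ is a direct summand of $M^c(U)$.

Blow up $Y_0\times0$ and $Y_1\times1$. The strict transform of $W\times\P^1$ is isomorphic to $W\times\P^1$, and meets each exceptional divisor transversally along a copy of $W$. Blow it up in turn. This displays $U$ as in Lemma \ref{open}.
\end{proof}

\subsection{Effacement}

\begin{defn}
A morphism $u:\un\to M$ in $\cD$ is \emph{effaceable} if it factors through a ghost $\un\to T$ with $T\in\cD_{\le1}$.
\end{defn}

\begin{thm}\label{efface}
Let $Y\in\cV$, $w\ge0$ and $B=M(Y)\{-w\}$. Let $y:\un\to B$ be a ghost.\\
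a) The morphism $y$ is effaceable.\\
b) Let $g:Y\to X$ be a morphism, with $X\in\cV$, such that $g_*y=0$. Put $C=M(X)\{-w\}$. Then $y$ has an effaceable lift to $\fib(g_*:B\to C)$.
\end{thm}

\begin{proof}
Put $M=B$ in a) and $M=\fib(g_*)$ in b). We first construct morphisms
\[\un\by{u'}N\by{\phi}M\]
such that $u=\phi u'$ lifts $y$, $N\in\cD_{\le1}$, and $\cone(\phi)$ has a $1$-skeleton.

By Theorem \ref{theta}, $y=\sum n_j[W_j\to Y]$ with $W_j\in\cV$ connected of dimension $w$. In a) we take $N=M(\coprod W_j)\{-w\}$, and apply Proposition \ref{square} to a square with two empty vertices.

In b), Theorem \ref{theta} shows that $\sum n_j[W_j\to X]$ is a sum of elementary relations $\sum_an_{la}[W_{la}]$, witnessed by varieties $W'_l$. Put
\[W=\coprod_jW_j\amalg\coprod_{l,a}W_{la},\qquad Y_0=Y\amalg\coprod_lW'_l .\]
Let $Y_1$ be the disjoint union of one representative for each $X$-isomorphism class of components of $W$. We get a square as in Proposition \ref{square}. Its complex has the subcomplex $[Y]\to[X]$, with quotient $[W]\to[\coprod W'_l\amalg Y_1]$. Let $N$ be the motive of this quotient, with $W$ in degree $0$, twisted by $\{-w\}$. Let $\phi:N\to M$ be the connecting morphism, so that $\cone(\phi)=K\{-w\}[-1]$. We have $N\in\cD_{\le1}$ for reasons of dimension. The cycle
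\[\sum n_j[W_j]-\sum n_{la}[W_{la}]\in\CH_w(W)\]
vanishes on each $W'_l$ and on $Y_1$. It therefore lifts to the desired $u'$.

In both cases $u$ is a ghost: in b), the kernel of $H_0(M)\to H_0(B)$ is a quotient of $H_1(C)$, which has weight $-1$. The octahedral axiom gives a triangle
\[\cone(u)\to\cone(\phi)\to\cone(u')[1]\by{+1}\]
whose last term is in $\cD_{\le2}$. By Lemma \ref{modify}, there is a $1$-skeleton $N'\to\cone(u)$. The composition $\epsilon:N'[-1]\to\cone(u)[-1]\to\un$ satisfies $u\epsilon=0$, and it is onto on $H_0$ because $u$ is a ghost. We take $T=\cone(\epsilon)$.
\end{proof}

\begin{cor}\label{chain}
Let $m\ge1$. In the situation of Theorem \ref{efface} a), there is a factorisation $y=\phi^0v$ in $\cC_m$, where $v:\un\to T^0$ is a ghost and $h_j(T^0)=0$ for $j>1$. In the situation of b), one can moreover find a commutative diagram in $\cC_m$
\[\begin{CD}\un@>v>>T^0@>d>>T^1\\@|@V{\phi^0}VV@V{\phi^1}VV\\ \un@>y>>B@>{g_*}>>C\end{CD}\]
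in which $d$ is a ghost, $dv=0$, and $h_j(T^1)=0$ for $j>2$.
\end{cor}

\begin{proof}
Apply $t$ to $\un\to T\to M$, and pass to $K^b(\cC_m)$. The ideal $\cI$ is nilpotent in $\cC_m$, with semi-simple quotient. So a differential which is not a ghost is invertible between two nonzero direct summands, which can be cancelled. Thus $t(T)$ is homotopy equivalent to a complex $T^\bullet$ whose differentials are ghosts. By \eqref{grW}, $H_j(T^i)=\gr^W_{-j}H_{j-i}(T)$, which vanishes for $j>i+1$. The same formula shows that $v$ is a ghost. The equality $\phi^0v=y$ holds exactly, since $t(M)$ has no term in degree $-1$.
\end{proof}

\section{Saito's filtration}

\subsection{The graded category $A$}
The groups $\gr^n=\cI^n/\cI^{n+1}$ are bifunctors on $\cC/\cI$, and they extend to $\cS$. They form a graded tensor category, which is generated by $\gr^1$ over $\gr^0=\cS$.

\begin{lemma}\label{bound}
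If $P\in\cS_i$, $Q\in\cS_j$ and $j-i>n$, then $\gr^n(P,Q)=0$.
\end{lemma}

\begin{proof}
The case $n=0$ is clear, and the case $n>1$ follows from the case $n=1$ by composition. For $n=1$, duality reduces us to $P=\un$ and $Q=h_j(B)$, with $j\ge2$ and $B$ as in Theorem \ref{efface}. By Corollary \ref{chain} with $m=2$, any element of $\gr^1(\un,Q)$ factors through $h_j(T^0)=0$.
\end{proof}

\begin{defn}
For $P=\bigoplus P_i$ and $Q=\bigoplus Q_i$ in $\cS$, we put
\[A^n(P,Q)=\bigoplus_i\gr^n(P_i,Q_{i+n})\qquad(n\ge0).\]
\end{defn}

This defines a graded category $A$ with $A^0=\cS$. By Lemma \ref{bound}, it is generated by $A^1$.

\subsection{Symbols}
Fix $m\ge1$. By lifting idempotents, choose for each $M\in\cC_m$ a decomposition $M=\bigoplus M_i$ with $h(M_i)=h_i(M)$. By Lemma \ref{bound}, every morphism $M_i\to N_{i+e}$ with $0\le e\le m$ lies in $\cI^e$. So a morphism $f:M\to N$ has \emph{symbols}
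\[f_e\in A^e(h(M),h(N))\qquad(0\le e<m),\]
given by its components $M_i\to N_{i+e}$ modulo $\cI^{e+1}$. They satisfy
\begin{equation}\label{symb}
(gf)_e=\sum_{a+b=e,\ a,b\ge0}g_af_b .
\end{equation}
Indeed, if one factor of a component of $gf$ lowers the degree, the other raises it by more than $e$, and so lies in $\cI^{e+1}$. If $f\in\cI^e$, then $f_a=0$ for $a<e$, and $f_e$ is read off from the class of $f$ in $\gr^e$.

\subsection{The filtration}\label{ssF}
Here is the definition of \cite{SS} (see also \cite[\S3]{CH}), with correspondences taken in $\cV$.

\begin{defn}
For $M\in\cC$, put $F^0\CH(M)=\CH(M)$ and
\[F^{\nu+1}\CH(M)=\sum f\bigl(F^\nu\CH(N)\bigr),\]
where $f$ runs through the morphisms $N\to M$ of $\cC$ such that $H_\nu(f)=0$. We write $F^\infty=\bigcap F^\nu$.
\end{defn}

This filtration is functorial and decreasing. It satisfies $F^1=\cI$ and $\cI^\nu\subset F^\nu$. Jannsen \cite{J3} showed under the standard conjectures that a Bloch--Beilinson filtration must consist of the powers of homological equivalence. The following is an unconditional counterpart.

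\begin{prop}\label{saito}
a) The inclusion $\cI^\nu\subset F^\nu$ induces natural isomorphisms
\[A^\nu(\un,h_\nu(M))\simeq\gr^\nu_F\CH(M).\]
b) For $X\in\cV$ we have $F^{r+1}\CH^r(X)=F^\infty\CH^r(X)$.\\
c) The filtration is compatible with products.
\end{prop}

\begin{proof}
a) Take symbols in $\cC_m$, with $m>\nu$. By \eqref{symb} and induction on $\nu$, any $z\in F^\nu$ has $z_e=0$ for $e<\nu$, and $(fz)_\nu=f_0z_\nu$. Hence $z\mapsto z_\nu$ defines a map $\gr_F^\nu\CH(M)\to A^\nu(\un,h_\nu(M))$. Its restriction to $\cI^\nu$ is the natural projection, so it is onto.

Let $\pi\in\End_\cC(M)$ lift the projector onto $M_\nu$. For $z\in F^\nu$ we have $z-\pi z\in F^{\nu+1}$, because $H_\nu(1-\pi)=0$. If $z_\nu=0$, then $\pi z\in\cI^{\nu+1}\subset F^{\nu+1}$. This proves injectivity.

b) We may assume $r\le\dim X$ and $r<\nu\le2r$. Then $H^{2r-\nu}(X)$ injects into $H^{2r-\nu}(Y)$ for a smooth linear section $Y$ of dimension $2r-\nu<r$. By a) and semi-simplicity, $\gr^\nu_F\CH^r(X)$ injects into $\gr^\nu_F\CH^r(Y)=0$.

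c) By the proof of a), $z\in F^\nu$ if and only if its component in $M_e$ lies in $\cI^{e+1}$ for $0\le e<\nu$, for any choice of decomposition. Apply this to the tensor product of two decompositions.
\end{proof}

\section{Quadraticity}

\subsection{A normal form for ghosts}
Corollary \ref{chain} concerns morphisms of varieties. The next lemma lets us apply it to correspondences.

\begin{lemma}\label{normal}
Let $X,Y\in\cV$ be equidimensional, $d=\dim X$, and let $H_X$ be a very ample class on $X$. Let $c\in\CH_\delta(Y\times X)$ be homologically trivial, with $0\le\delta<d$. Then $c=g_*\circ c'$, where $g:V\to X$ is a morphism with $V\in\cV$, $c'$ is a correspondence from $Y$ to $V$, and
\[g_*H_d(V)\subset H_X\cap H_{d+2}(X).\]
\end{lemma}

\begin{proof}
Let $P=Y\times X$, with a very ample class $H=H_Y+H_X$. The codimension $r$ of $c$ exceeds $\dim Y$, so $H^r$ is divisible by $H_X$.

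Choose $\kappa\in K_0(P)$ with $\ch(\kappa)=Nc$ for some integer $N>0$. We may write $\kappa=[E_0]-b[\cO(-a)]$, with $E_0$ a vector bundle and $b>0$. Let $E=E_0(l)$, with $l$ so large that $\xi=\cO(1)$ is very ample on $\pi:\P(E)\to P$. Then $E$ has rank $b$, and
\[\ch(E)=e^{lH}\bigl(Nc+be^{-aH}\bigr).\]
It follows that the Segre classes $\sigma_j=\pi_*\xi^{b-1+j}$ are cohomologous to multiples of $H^j$, and that $\sigma_r\in(r-1)!\,Nc+\Q H^r$ in $\CH^r(P)$.

Let $V_1\subset\P(E)$ be a general intersection of $b-1+r$ divisors in $|\xi|$, and $V_2\subset P$ one of $r$ divisors in $|H|$. Put $V=V_1\amalg V_2$, and let $g:V\to X$ be the projection. As $c$ is a linear combination of the images of $[V_1]$ and $[V_2]$, it factors through $g_*$.

Finally $H_d(V_i)=H^{2\delta-d}(V_i)$, and $2\delta-d<\dim V_i$. By the weak Lefschetz theorem this group is restricted from $\P(E)$, respectively from $P$. Its image in $H^*(P)$ therefore lies in $\sum_{j\ge r}\sigma_j\,H^*(P)$, respectively in the ideal generated by $H^r$. Both consist of multiples of $H_X$, and we conclude by the projection formula.
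\end{proof}

\subsection{The theorem}
Let $\tilde A$ be the graded category generated over $\cS$ by the bimodule $A^1$, subject to the relations which hold in $A^2$. The functor $\tilde A\to A$ is surjective in all degrees and bijective in degrees $\le2$.

\begin{thm}\label{quadratic}
The functor $\tilde A\to A$ is an isomorphism.
\end{thm}

\begin{proof}
Let $n\ge3$, and assume that $\tilde A^j=A^j$ for $j<n$. Let $x\in\tilde A^n(P,Q)$ have image $0$ in $A^n$. We show that $x=0$.

\emph{Step 1. Reductions.} The functors $P\otimes-$ and $P^\vee\otimes-$ act on $A$ and preserve degrees, so they act on $\tilde A$. They remain adjoint there: the unit and counit have degree $0$, and their naturality may be checked on generators. Hence we may assume that $P=\un$, and that $Q\in\cS_n$ is simple.

Choose a connected $X\in\cV$ of minimal dimension such that a Tate twist of $Q$ is a summand of $h(M(X))$. By the weak and hard Lefschetz theorems, this twist embeds in the primitive part of the middle homology. Thus $\dim X=2w+n$ for some $w\in\Z$, and $Q$ is a summand of the primitive part of $h_n(C)$, where $C=M(X)\{-w\}$. We view $x$ in $\tilde A^n(\un,h_n(C))$.

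\emph{Step 2. A pairing.} Let $f:\un\to B$ and $c:B\to C$ be ghosts in $\cC_n$. Their symbols have degree $<n$, so they may be viewed in $\tilde A$. Put
\[\langle c,f\rangle=\sum_{j=1}^{n-1}c_{n-j}f_j\in\tilde A^n(\un,h_n(C)).\]
If $\phi$ is any morphism for which the compositions are defined, then
\begin{equation}\label{balanced}
\langle c\phi,f\rangle=\langle c,\phi f\rangle .
\end{equation}
Indeed, by \eqref{symb} in degrees $<n$, both sides are the sum of the $c_a\phi_bf_j$ with $a+b+j=n$ and $a,j\ge1$.

\emph{Step 3. Lifting the relation.} Using direct sums, write $x$ as the product of an element of $A^1$ and an element of $\tilde A^{n-1}=A^{n-1}$. Extend these by zero and lift them to $f\in\cI(\un,B)$ and $c\in\cI^{n-1}(B,C)$ in $\cC$. Then $x=c_{n-1}f_1$ and $cf\in\cI^{n+1}$. Write $cf=c''f''$, with $f''\in\cI$ and $c''\in\cI^n$. Replace $f$ by $(f,f'')$ and $c$ by $(c,-c'')$. This does not change $c_{n-1}f_1$, and now $cf=0$ in $\cC$. Enlarging $B$, we may assume that $B=M(Y)\{-w_1\}$ with $Y$ equidimensional.

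The correspondence $c$ has dimension $\delta=\dim Y+w-w_1$. We are free to replace $X$ by $X\times\P^1\times\P^1$ and $w$ by $w+1$, embedding the old $C$ in the new one through the difference of the two rulings. This keeps $Q$ primitive, and it increases $\delta$ by $1$ and $\dim X$ by $2$. So we may assume that $w\ge0$ and $0\le\delta<\dim X$.

Write $c=g_*c'$ as in Lemma \ref{normal}. Let $e\in\End(C)$ lift the projector onto the primitive part of $h_n(C)$. Then $eg_*$ is a ghost. The cycle $y=c'f$ is a ghost with $g_*y=0$. By \eqref{balanced},
\[x=e_0c_{n-1}f_1=\langle ec,f\rangle=\langle eg_*,y\rangle .\]

\emph{Step 4. Effacement.} Apply Corollary \ref{chain} to $g$ and $y$, with $m=n$. By \eqref{balanced} again,
\[x=\langle eg_*\phi^0,v\rangle=\langle e\phi^1d,v\rangle .\]
As $h_j(T^0)=0$ for $j>1$, the only nonzero symbol of $v$ is $v_1$. As $d_0=0$ and $h_j(T^1)=0$ for $j>2$, the only nonzero symbol of $d$ on $h_1(T^0)$ is $d_1$. Therefore
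\[x=(e\phi^1)_{n-2}\,d_1v_1 .\]
But $d_1v_1=(dv)_2=0$ in $A^2=\tilde A^2$. So $x=0$.
\end{proof}

\part{Mixed motives}

\section{The abelian category $\cM$}

\subsection{Definition}\label{ssM}
We use the form of Nori's construction given in \cite{BVP} and \cite{IM}. The category of finitely presented additive presheaves on $\cD$ is abelian. The Yoneda functor is the universal homological functor to an abelian category, and every finitely presented presheaf is the image of a morphism of $\cD$ \cite[Ch.~5]{Ne}. In particular $H_0$ extends to an exact functor on this category.

\begin{defn}
We denote by $\cM$ the quotient of this category by the kernel of $H_0$. We write $\bH_0:\cD\to\cM$ for the resulting homological functor, and $\bH_n(M)=\bH_0(M[-n])$.
\end{defn}

By construction, a homological functor $G:\cD\to\cB$ such that
\begin{equation}\label{univ}
H_0(f)=0\ \Rightarrow\ G(f)=0
\end{equation}
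factors through an exact functor $\cM\to\cB$. Thus $\cM$ has faithful exact Betti, Hodge and $\ell$-adic realisations.

Every object of $\cM$ is a subquotient of some $\bH_0(M)$. By \S\ref{ssW}, the weight filtration of its Hodge realisation comes from a filtration $W$ by subobjects. The functors $W_m$ and $\gr^W_m$ are exact, since this can be checked on realisations. It follows that a subobject $E'\subset E$ is determined by $\gr^WE'\subset\gr^WE$.

\begin{lemma}\label{window}
If $E\in\cM$ has weights in $[-b,-a]$, it is a subquotient of some $\bH_0(M)$, where $M$ is built from objects $M^i[-i]$ with $M^i\in\cC$ and $a\le i\le b$.
\end{lemma}

\begin{proof}
The map $\bH_0(w_{\le m}M)\to W_m\bH_0(M)$ is onto, and $\bH_0(M)/W_m\to\bH_0(w_{>m}M)$ is injective. Truncate on both sides.
\end{proof}

\subsection{Linear complexes}
The following notion is borrowed from Koszul duality \cite{BGS}.

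\begin{defn}
A \emph{linear complex} is a family of objects $P_i\in\cS_i$, almost all zero, with elements $\partial\in A^1(P_i,P_{i+1})$ such that $\partial^2=0$ in $A^2$. Morphisms are families of morphisms of $\cS$ which commute with $\partial$. We call this category $\cL$.
\end{defn}

As $\cS$ is semi-simple, the bifunctors $A^n$ are exact. So $\cL$ is abelian, with kernels and cokernels computed termwise.

\begin{prop}\label{L}
There is a faithful exact functor $L:\cM\to\cL$ with the following property. If $t(M)=(M^\bullet,d)$, then
\[L(\bH_0M)_i=H^i\bigl(h_i(M^\bullet),d_0\bigr),\]
and $\partial$ is induced by the symbol $d_1$.
\end{prop}

\begin{proof}
Take symbols in $\cC_3$. By \eqref{symb},
\[d_0^2=0,\qquad d_0d_1+d_1d_0=0,\qquad d_1^2=-d_0d_2-d_2d_0 .\]
So $d_1$ induces an operator of square zero on the cohomology of $d_0$. If $f$ is a morphism of complexes, $f_0$ commutes with $d_0$, and $f_0d_1-d_1f_0=d_0f_1-f_1d_0$. So $f_0$ induces a morphism of linear complexes, which depends only on the homotopy class of $f$. We get a functor $\cD\to\cL$, which is homological since it is so termwise.

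By \eqref{grW}, the Betti realisation of its $i$-th term is $\gr^W_{-i}H_0$. Hence it satisfies \eqref{univ}, and the induced functor $L$ kills no nonzero object.
\end{proof}

The functor $\bigoplus_i\bH_i:\cC\to\cM$ kills $\cI$, so it induces $\iota:\cS\to\cM$.

\begin{cor}\label{pure}
The functor $\iota$ identifies $\cS_i$ with the full subcategory of objects of $\cM$ which are pure of weight $-i$. In particular this subcategory is semi-simple.
\end{cor}

\begin{proof}
We have $L\iota(P)=(P,0)$. As $L$ is faithful and exact, $\iota$ is fully faithful and preserves simple objects. Its essential image is thus stable under subquotients. By Lemma \ref{window}, it contains all pure objects.
\end{proof}

From now on we omit $\iota$. For $X\in\cV$, we write $H^j(X)(r)$ and $H_j(X)$ for the corresponding pure objects of $\cM$.

\section{Beilinson's formula}\label{sformula}

\subsection{Weights and Ext groups}
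Part a) of the next lemma is proved in the appendix on weight filtrations of \cite{BVK}. We recall the argument, since it also gives b).

\begin{lemma}\label{ext}
a) If $E$ has weights $\le a$ and $E'$ has weights $>a-n$, then $\Ext^n_\cM(E,E')=0$.\\
b) Let $P\in\cS_i$ and $Q\in\cS_{i+n}$, with $n\ge1$. Every element of $\Ext^n_\cM(P,Q)$ is a Yoneda product of $n$ extensions between pure objects of consecutive weights.
\end{lemma}

\begin{proof}
a) This is clear for $n=0$. For $n=1$ we may assume $E$ and $E'$ pure. The extension is then split by $W$ if their weights differ, and by Corollary \ref{pure} otherwise. For $n>1$, write a class as $\gamma\beta$, with $\beta\in\Ext^1(E,G)$ and $\gamma\in\Ext^{n-1}(G,E')$. By the case $n=1$, $\beta$ comes from $W_{a-1}G$, on which $\gamma$ vanishes by induction.

b) In the same way we may assume that $G=W_{-i-1}G$. By a), $\gamma$ vanishes on $W_{-i-2}G$, so we may replace $G$ by $\gr^W_{-i-1}G$. Now use induction on $n$.
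\end{proof}

\subsection{The extension attached to a ghost}
A ghost $f:M\to N$ in $\cD$ yields exact sequences
\[0\to\bH_{i+1}(N)\to\bH_i(\fib f)\to\bH_i(M)\to0 .\]
Their classes $\alpha(f)$ are natural in $M$ and $N$, hence additive in $f$. They vanish if $f$ is a composition of two ghosts. We get natural maps
\[\alpha:A^1(P,Q)\to\Ext^1_\cM(P,Q)\qquad(P\in\cS_i,\ Q\in\cS_{i+1}).\]

\begin{lemma}\label{alpha}
a) The maps $\alpha$ are surjective.\\
b) If $a,b\in A^1$ satisfy $ba=0$, then $\alpha(b)\alpha(a)=0$.
\end{lemma}

\begin{proof}
a) Let $E$ be an extension of $P$ by $Q$. By Lemma \ref{window}, it is a subquotient of $\bH_i(\fib d)$ for some $d:M\to N$ in $\cC$. Let $p\in\End(M)$ lift a projector of $h(M)$ onto $\ker h_i(d)$. Then $dp$ is a ghost, and $G=\bH_i(\fib dp)$ maps onto $\bH_i(\fib d)$. So $E=E'/E''$, with $E''\subset E'\subset G$. Choose a section of $\gr^W_{-i}E'\to P$, and extend $\gr^W_{-i-1}E'\to Q$ to $\gr^W_{-i-1}G$. The class of $E$ is obtained from $\alpha(dp)$ by pull-back and push-out along these two maps.

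b) Lift $a$ and $b$, extended by zero, to ghosts $f$ and $g$ of $\cC$. Then $gf=g'f'$, with $f'\in\cI$ and $g'\in\cI^2$. As $\alpha(g')=0$, we may replace $f$ by $(f,f')$ and $g$ by $(g,-g')$, and assume that $gf=0$. Then $f$ lifts to a morphism $\tilde f$ with target $\fib(g)$, which is a ghost for reasons of weights. So $\alpha(f)$ lifts to a class $\alpha(\tilde f)$ with values in the middle term of the extension $\alpha(g)$. Hence $\alpha(g)\alpha(f)=0$.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
For $P\in\cS_i$, $Q\in\cS_{i+n}$ and $n\ge0$, the map $\alpha$ extends multiplicatively to an isomorphism
\[A^n(P,Q)\by{\sim}\Ext^n_\cM(P,Q).\]
Consequently, for all $X\in\cV$ and all $r,\nu\ge0$, there are isomorphisms
\[\gr^\nu_F\CH^r(X)\by{\sim}\Ext^\nu_\cM\bigl(\un,H^{2r-\nu}(X)(r)\bigr)\]
which commute with the action of correspondences.
\end{thm}

\begin{proof}
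The case $n=0$ is Corollary \ref{pure}. By Lemma \ref{alpha} b), $\alpha$ extends to $\tilde A$, which equals $A$ by Theorem \ref{quadratic}. The extension is surjective by Lemmas \ref{ext} b) and \ref{alpha} a).

For injectivity, view $A$ as an additive category, and a linear complex as an object of $C^b(A)$ with $P_i$ in degree $i$. Total complexes give a triangulated functor $K^b(\cL)\to K^b(A)$. An acyclic complex of $\cL$ is split exact in each index $i$, so its total complex is contractible. We thus get triangulated functors
\[D^b(\cM)\by{L}D^b(\cL)\to K^b(A).\]
Their composition sends $P$ to $P[-i]$, and induces a map
\[\rho:\Ext^n_\cM(P,Q)\to\Hom_{K^b(A)}(P[-i],Q[-i])=A^n(P,Q).\]
For $a\in A^1$, Proposition \ref{L} shows that $L$ sends the extension $\alpha(a)$ to the two-term complex with differential $\pm a$. Hence $\rho\alpha(a)=\pm a$. As $\rho$ is compatible with composition, $\rho\alpha$ is the identity of $A^n(P,Q)$ up to a sign depending only on $i$ and $n$.

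The second assertion follows from the first and Proposition \ref{saito} a).
\end{proof}

\begin{cor}\label{surfaces}
a) For $X\in\cV$ and $\nu>r$, we have $\Ext^\nu_\cM(\un,H^{2r-\nu}(X)(r))=0$. In particular $\Ext^2_\cM(\un,\un(1))=0$.\\
b) Let $X$ be any smooth projective geometrically connected surface, and $T(X)\subset\CH_0(X)$ its Albanese kernel. Then
\[\Ext^1_\cM(\un,H_1(X))\simeq\Alb_X(k)\otimes\Q,\qquad\Ext^2_\cM(\un,H_2(X))\simeq T(X)/F^3 .\]
\end{cor}

\begin{proof}
Part a) follows from Proposition \ref{saito} b). For b), we need $F^2\CH_0(X)=T(X)$. A morphism of $\cC$ which kills $H_1$ acts by zero on the corresponding intermediate Jacobians, so $F^2\subset T(X)$. Conversely, $T(X)$ is the image of Murre's projector $\pi_2$ \cite{Mu}. As $\pi_2=\pi_2^2$ kills $H_0$ and $H_1$, this image lies in $F^2$.
\end{proof}

\section{Conjectures of Beilinson and Deligne}

\subsection{Nori's cycle map}
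By a \emph{Bloch--Beilinson filtration} on $\cV$ we mean a family of finite decreasing filtrations $G^\nu\CH^r(X)$, $X\in\cV$, such that:
\begin{itemize}
\item $G^0=\CH^r$ and $G^1=\CH^r_{\mathrm{hom}}$;
\item $G$ is compatible with products and correspondences;
\item a correspondence which is zero on $H^{2r-\nu}$ is zero on $\gr^\nu_G\CH^r$.
\end{itemize}
For such a filtration, $F\subset G$ by induction. By Proposition \ref{saito}, one exists if and only if $F^\infty=0$.

Let $\NM$ be Nori's category of mixed motives over $k$. There is a triangulated tensor functor $R:\DM\to D^b(\NM)$ lifting the Betti realisation (Nori; see \cite{CG,Tu}). The functor $H^0R$ identifies $\NM$ with the category obtained from $\DM$ by the construction of \S\ref{ssM} \cite[\S2]{IM}. For any smooth projective $X$, $R$ induces a cycle map
\[\cl:\CH^r(X)\to\Hom_{D^b(\NM)}\bigl(\un,R(M(X)^\vee)(r)[2r]\bigr).\]

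\begin{thm}\label{equivalence}
a) The map $\cl$ is surjective for all $X$ and $r$ if and only if the Lefschetz standard conjecture holds for all smooth projective $k$-varieties. Its kernel is then $F^{r+1}\CH^r(X)$.\\
b) It is bijective for all $X$ and $r$ if and only if, in addition, a Bloch--Beilinson filtration exists.
\end{thm}

\begin{proof}
By the hard Lefschetz theorem and Deligne's criterion \cite{D1}, $R(M)$ is the sum of its shifted homology objects for any Chow motive $M$. If $\cl$ is always surjective, then $R$ is full on Chow motives. The inverses of the hard Lefschetz isomorphisms are morphisms of $\NM$, so they are algebraic.

Conversely, assume the Lefschetz conjecture. Then $\cD=\DM$ and $\cM=\NM$. The truncations of $R(M)$ define a finite filtration $G$ on $\Hom(\un,R(M))$, with $\gr^\nu_G=\Ext^\nu(\un,\bH_\nu M)$. By induction, $\cl(F^\nu)\subset G^\nu$. If $f$ is a ghost, the matrix of $R(f)$ in any splittings is strictly triangular, and its entries $\bH_i\to\bH_{i+1}[1]$ are $\pm\alpha(f)$. So the leading term of $\cl(f_\nu\cdots f_1)$, for ghosts $f_j$, is $\pm\alpha(f_\nu)\cdots\alpha(f_1)$. Thus $\gr^\nu\cl$ is, up to sign, the isomorphism of Theorem \ref{main}. Hence $\cl$ is onto, with kernel $F^\infty=F^{r+1}$. This proves a), and b) follows.
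\end{proof}

\subsection{Extensions of $1$-motives}
Let $\cM_1$ be the abelian category of Deligne's $1$-motives up to isogeny. We use three facts from \cite{BVK}. This category has cohomological dimension $\le1$. There is a fully faithful functor $\Tot:D^b(\cM_1)\to\DM$, whose image is generated by curves and so lies in $\cD$. It sends a pure $1$-motive of weight $-i$ to $P[-i]$, where $P\in\cC$ has homology in degree $i$ only. In particular $\bH_0\Tot:\cM_1\to\cM$ is exact.

\begin{thm}\label{deligne}
Suppose that a Bloch--Beilinson filtration exists on $\cV$. Then the essential image of $\cM_1\to\cM$ is closed under extensions.
\end{thm}

\begin{proof}
\emph{Step 1.} As $F^\infty=0$, the ideal $\cI(M,M)$ is nilpotent for each $M\in\cC$. So idempotents lift from $\cS$ to $\cC$, and each $M\in\cC$ is a sum of objects $M_i$ with homology in degree $i$. By Proposition \ref{saito} a),
\begin{equation}\label{murre}
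\Hom(M_i,N_j)=\begin{cases}A^{j-i}(h_iM,h_jN)&\text{if }j\ge i,\\0&\text{if }j<i.\end{cases}
\end{equation}
We identify $\cS_i$ with a full subcategory of $\cC$.

We must show that $\Ext^1_{\cM_1}\to\Ext^1_\cM$ is onto. As $\Ext^2_{\cM_1}=0$, d\'evissage reduces us to pure $1$-motives. If the weight drops by $0$ or less, the target vanishes by Lemma \ref{ext} a). If it drops by $1$, we use Lemma \ref{alpha} a), \eqref{murre} and the full faithfulness of $\Tot$. It remains to show that any extension $E$ of $P\in\cS_0$ by $Q\in\cS_2$ is of the form $\bH_0(\fib\epsilon)$, for some $\epsilon:P\to Q[-1]$ in $\cD$.

\emph{Step 2.} By Lemma \ref{window}, $E=E'/E''$ with $E''\subset E'\subset\bH_0(M)$, where $M$ is built from $M^0$, $M^1[-1]$ and $M^2[-2]$. A section of $\gr_0^WE'\to P$ defines a morphism $P\to M^0$. Pull $M$ back along it. The new $\bH_0(M)$ maps onto the inverse image of $P$ in the old one. So we may replace $E'$ and $E''$ by their inverse images without changing $E$.

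Dually, extend $\gr^W_{-2}E'\to Q$ to $\gr^W_{-2}\bH_0(M)$, and push $M$ out along the resulting morphism $M^2\to Q$. We are reduced to the case
\[M=\fib(\delta:K\to Q[-1]),\qquad K=\fib(d:P\to M^1),\]
with $\gr^W\bH_0(M)=(P,M^1_1,Q)$ and
\[\gr^WE'=(P,S,Q),\qquad\gr^WE''=(0,S,0)\]
for a summand $S$ of $M^1_1$. Let $d':M^1\to Q$ be induced by $\delta$.

\emph{Step 3.} Put $M'=S\oplus\bigoplus_{j\ge2}M^1_j$. We claim that $d$ factors through $M'$ and that $d'$ vanishes on $M'$. By \eqref{murre} and the description of $\gr^W\bH_0(M)$, $d$ has no component in degree $\le0$, and $d'$ vanishes in degrees $\ge2$. In degree $1$, the claim expresses that $L(E')$ and $L(E'')$ are subcomplexes of $L(\bH_0M)=(P\to M^1_1\to Q)$.

Let $K'=\fib(P\to M')$. The restriction of $\delta$ to $K'$ vanishes on $M'[-1]$, so it factors through some $\epsilon:P\to Q[-1]$. Thus $\tilde M=\fib(\delta|_{K'})$ maps both to $M$ and to $\fib\epsilon$. We have $\gr^W\bH_0(\tilde M)=(P,S,Q)$. Since subobjects are determined by their graded pieces, the first map identifies $\bH_0(\tilde M)$ with $E'$, and the second identifies $E'/E''$ with $\bH_0(\fib\epsilon)$.
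\end{proof}

\end{document}
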